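\documentclass[11pt,a4paper]{article}
\usepackage{jheppub}
\usepackage{amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\MM{\mathcal{M}}
\def\WW{\mathcal{W}}
\def\UU{\mathcal{U}}
\def\DD{\mathcal{D}}
\def\pd{\partial}
\def\tr{\operatorname{tr}}
\def\ad{\operatorname{ad}}
\def\Ad{\operatorname{Ad}}
\def\dist{\operatorname{dist}}

\title{Existence, connectedness and bubbling for singular monopoles on $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\abstract{We classify solutions of the Bogomolny equation on $\R^3$ with 't Hooft defects and maximal symmetry breaking, for every compact semisimple gauge group and arbitrary positions and charges of the defects. Scattering along a family of parallel lines is shown to be a homeomorphism from the moduli space onto an explicit variety of rational matrices. This proves the conjectures of Moore, Royston and Van den Bleeken that the moduli space is non-empty exactly when the relative magnetic charge is a non-negative sum of simple co-roots, and that it is then connected. The homeomorphism extends across monopole bubbling. For one defect it identifies the partially compactified moduli space with a generalized slice in the affine Grassmannian.}

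\begin{document}
\maketitle

\section{Introduction and summary}

Monopoles in the presence of 't Hooft defects appear throughout supersymmetric gauge theory. Their moduli spaces govern semiclassical framed BPS states, and they are expected to be Coulomb branches of three-dimensional quiver theories. Much of what is believed about these spaces comes from branes or from algebraic models, and has not been derived from the equation that defines them.

In this paper we study solutions of $F=\star DX$ on $\UU=\R^3\setminus\{\vec x_n\}_{n=1}^{N_t}$, with 't Hooft charges $P=(P_n)$, asymptotic magnetic charge $\gamma$, and regular Higgs vev $X_\infty$. Call the moduli space $\MM(P)$. The vev determines the positive roots and the simple co-roots $H_I$. Let $P_n^-$ be the anti-dominant Weyl image of $P_n$, and define the relative charge
\begin{equation}
\tilde\gamma=\gamma-\sum_nP_n^-=\sum_I\tilde m^IH_I~.
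\end{equation}
We write $\tilde\gamma\ge0$ if all $\tilde m^I$ are non-negative integers.

Moore, Royston and Van den Bleeken computed the formal dimension of $\MM(P)$ to be $4\sum_I\tilde m^I$ \cite{MRV1}. They conjectured that $\MM(P)$ is non-empty if and only if $\tilde\gamma\ge0$, and that it is connected. In \cite{MRV2} they motivated the first conjecture for $\mathfrak{su}(N)$ by counting D1-strings between bent D3-branes. They also gave a qualitative picture of monopole bubbling, in which smooth monopoles fall into a defect and screen its charge.

We prove both conjectures by classifying all solutions. Write $P'\preceq P$ if $P_n'^--P_n^-\ge0$ for every $n$, and set
\begin{equation}
\widehat\MM=\bigsqcup_{P'\preceq P}\MM(P')~,\qquad \widehat\WW=\bigsqcup_{P'\preceq P}\WW(P')~,
\end{equation}
with charges taken up to the Weyl group. Here $\WW(P)$ is a variety of rational matrices $S(z)$, defined in section \ref{sec:W}. The topology on $\widehat\MM$ is that of smooth convergence away from the defects with uniform control at infinity (section \ref{sec:far}). It allows bubbling.

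\begin{theorem}
Let $G$ be compact, connected and semisimple, let $X_\infty$ be regular, and let the distinct points $\vec x_n$ and the co-characters $P_n,\gamma$ be arbitrary.
\begin{enumerate}
\item[(a)] The scattering matrix defines a homeomorphism $\widehat\MM\to\widehat\WW$ that maps each $\MM(P')$ onto $\WW(P')$.
\item[(b)] $\MM(P)$ is non-empty if and only if $\tilde\gamma\ge0$.
\item[(c)] In that case $\MM(P)$ is path connected, and it is dense in $\widehat\MM$.
\end{enumerate}
\end{theorem}

Without defects, the classification by rational maps is due to Donaldson and Hurtubise \cite{Don84,Hur}, and to Jarvis for general $G$ \cite{Jarvis}. We follow Jarvis in correcting an approximate Hermitian metric. Kronheimer related defects to circle-invariant instantons \cite{Kron}, and Kapustin and Witten related them to Hecke modifications \cite{KW}. Classifications with defects are known on an interval or a circle times a compact surface, and on three-tori \cite{Norbury,CH,Smith,Moch}. On $\R^3$, the Nahm and bow constructions produce families of solutions for unitary groups \cite{CK,BC}. The recent preprint \cite{Maslov} obtains monopoles with collinear singularities from the positive Grassmannian.

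The variety $\widehat\WW$ is not new. Bullimore, Dimofte and Gaiotto proposed it as a description of the moduli space \cite{BDG}. Braverman, Finkelberg and Nakajima studied it as a generalized affine Grassmannian slice, and identified it with a Coulomb branch for simply laced $G$ \cite{BFN}. Its geometry is now well understood \cite{NT,MW,Zhou}. Tamagni \cite[appendix A]{Tamagni} gives a recent account of the map from monopoles to $\widehat\WW$, in which the identification of the two spaces is stated as an expectation. Our contribution is the proof of (a), including its behavior under bubbling. We know of no earlier proof of (a), (b) or (c) in this generality.

The paper is organized as follows. Section \ref{sec:setup} fixes definitions and lists the analytic results that we quote. Section \ref{sec:local} analyzes solutions near a defect and near infinity. Section \ref{sec:forward} constructs the scattering matrix, and section \ref{sec:inverse} inverts the construction. Section \ref{sec:bubbling} proves continuity, which completes (a). Section \ref{sec:algebra} deduces (b) and (c). In section \ref{sec:examples} we compare the results with the brane picture.

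\section{Singular monopoles and scattering data}\label{sec:setup}

\subsection{The moduli space}

We embed $G\subset SU(V)$ using a faithful self-dual representation, so $\mathfrak g$ consists of anti-Hermitian matrices. For $H$ in the Cartan subalgebra $\mathfrak t$, the matrix $iH$ acts on the weight $\mu$ by $\langle\mu,H\rangle$, and $z^H:=\exp(iH\log z)$. The Cartan torus is $T$. The unipotent subgroups of $G_\C$ for the positive and negative roots are $U_\pm$, with Lie algebras $\mathfrak n_\pm$.

Choose oriented coordinates $(x,y,t)$, put $z=x+iy$, and let $(z_n,t_n)$ be the position of $\vec x_n$. We choose the $t$-axis so that the $z_n$ are distinct. Set $r=|\vec x|$ and $r_n=|\vec x-\vec x_n|$. The Dirac solution of charge $\gamma$ is
\begin{equation}\label{dirac}
X^\gamma=X_\infty-\frac{\gamma}{2r}~,\qquad A^\gamma=\frac\gamma2(\pm1-\cos\theta)\,d\phi~,\qquad \hat e_-=\hat e_+(z/|z|)^\gamma~,
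\end{equation}
where $\hat e_\pm$ are unitary frames on the northern and southern patches.

A singular monopole is a smooth solution of $F=\star DX$ on a $G$-bundle over $\UU$, with two boundary conditions. Near $\vec x_n$ there is a gauge in which
\begin{equation}\label{bcdefect}
X=-\frac{P_n}{2r_n}+O(r_n^{-1/2})~,\qquad F=\frac{P_n}2\sin\theta_n\,d\theta_n\,d\phi_n+O(r_n^{-3/2})~.
\end{equation}
Outside a ball we are given frames $\hat e_\pm$, related as in \eqref{dirac}, in which
\begin{equation}\label{bcinfty}
X-X^\gamma=O(r^{-1-\delta})~,\qquad A-A^\gamma=O(r^{-1-\delta})~,\qquad F-F^\gamma=O(r^{-2-\delta})
\end{equation}
for some $0<\delta<1$.\footnote{Only the conditions on $X$ and $F$ are displayed in \cite{MRV2}. The condition on $A$ fixes the gauge at infinity. By Lemma \ref{lem:good} it can always be arranged, so it does not affect existence. When $P=0$ and $\gamma=0$ we count the vacuum as a solution.} The space $\MM(P)$ consists of these objects modulo isomorphisms that tend to $1$ at infinity in the frames $\hat e_\pm$.

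\subsection{The Bogomolny equation as an equation for a metric}

Put $\DD_t=D_t-iX$ and $\DD_{\bar z}=\frac12(D_x+iD_y)$. Two of the three Bogomolny equations say that $[\DD_t,\DD_{\bar z}]=0$. Hence the complexified principal bundle has local frames $e$ annihilated by both operators, which we call holomorphic. Two such frames differ locally by a holomorphic function of $z$.

A \emph{metric} will mean a reduction of the structure group from $G_\C$ to $G$. If $e=\hat e\,g$ with $\hat e$ unitary, the metric is represented in the frame $e$ by $h=g^\dagger g$. In that frame
\begin{equation}\label{chern}
A_{\bar z}=0~,\qquad A_z=h^{-1}\pd_zh~,\qquad A_t=iX=\tfrac12h^{-1}\pd_th~.
\end{equation}
One finds $F_{xy}-D_tX=\frac i2K(h)$, so the third equation is
\begin{equation}\label{K}
K(h):=4\,\pd_{\bar z}(h^{-1}\pd_zh)+\pd_t(h^{-1}\pd_th)=0~.
\end{equation}
This is the Hermitian Yang--Mills (HYM) equation for circle-invariant metrics on $\UU\times S^1$, with complex coordinates $z$ and $t+ix^4$. The Dirac solution has holomorphic frames $\hat e_\pm e^{f_\pm}$ with transition function $z^\gamma$, where
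\begin{equation}\label{fpm}
f_\pm=iX_\infty t\mp\frac{i\gamma}2\log(r\pm t)~,\qquad \pd_tf_\pm=iX^\gamma~.
\end{equation}

To compare two metrics we use
\[
\sigma(h,h')=\log\frac{\tr(h^{-1}h')}{\dim V}~.
\]
Since $V$ is self-dual, the eigenvalues of $h^{-1}h'$ come in reciprocal pairs. So $\sigma$ is symmetric and non-negative, vanishes only when $h=h'$, and bounds each metric in terms of the other. We quote four standard results.
\begin{itemize}
\item[(T1)] \emph{Comparison} \cite[Lemma 3.1]{Simpson}. One has $\Delta\sigma(h,h')\ge-|K(h)|_h-|K(h')|_{h'}$, and likewise on $\C^2$.
\item[(T2)] \emph{Dirichlet problem} \cite{Don92}. A holomorphic bundle on a compact connected K\"ahler manifold with non-empty boundary has a unique HYM metric with given smooth boundary values. Donaldson obtains it as the limit of the flow $h^{-1}\dot h=K(h)$. The flow preserves reductions to $G$, because $K(h)\in\mathfrak g_\C$ for these, so the result holds for metrics in our sense.
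\item[(T3)] \emph{Interior estimates} \cite[Proposition 1]{BS}, \cite[Theorem C.1]{JW}. If $h$ is HYM on a ball, all derivatives of $h_0^{-1}h$ on a smaller ball are bounded in terms of $\sup\sigma(h,h_0)$ and bounds on the curvature of $h_0$ and its derivatives.
\item[(T4)] \emph{Uhlenbeck's theorems} \cite{Uhl}. A connection with small curvature on a ball has a Coulomb gauge controlled by that curvature. A Yang--Mills connection with $L^2$ curvature on a punctured four-ball extends smoothly over the puncture, in a suitable gauge.
\end{itemize}
Let $h,h'$ solve \eqref{K} on $\UU$. The maximum principle applied to $\sigma-\varepsilon\sum_n1/r_n$, with $\varepsilon\to0$, gives
\begin{equation}\label{unique}
\sigma(h,h')\to0\ \text{ at infinity}~,\quad \sigma(h,h')=o(1/r_n)\ \text{ at each defect}\quad\Longrightarrow\quad h=h'~.
\end{equation}

\subsection{The space of scattering matrices}\label{sec:W}

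Let $S:\C\setminus\{z_n\}\to G_\C$ be holomorphic. We say that $S$ has \emph{type} $P_n$ at $z_n$ if
\begin{equation}\label{type}
S=g_+^{-1}\,(z-z_n)^{P_n}\,g_-
\end{equation}
with $g_\pm$ holomorphic and $G_\C$-valued near $z_n$. The type is defined up to the Weyl group. We say that $S$ has \emph{charge} $\gamma$ if for large $|z|$ it has a Gauss decomposition
\begin{equation}\label{gauss}
S=u_-\,z^\gamma e^{\ell}\,u_+~,\qquad u_\pm(z)\in U_\pm~,\qquad \ell(z)\in\mathfrak t_\C~,\qquad \ell(\infty)=0~.
\end{equation}
It is \emph{normalized} if also $u_\pm(\infty)=1$. We define $\WW(P)$ to be the set of normalized $S$ of charge $\gamma$ and types $P_n$.

Any $S$ of charge $\gamma$ can be normalized in exactly one way by $S\mapsto v_-Sv_+$, with $v_\pm:\C\to U_\pm$ entire. For an abelian unipotent group this is the splitting of a Laurent series. In general one repeats that splitting along the central series, and uniqueness follows from Liouville's theorem. Normalization is continuous and preserves types.

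Fix an integer $p$ larger than $|\langle\mu,P_n\rangle|$ for all $n$ and all weights $\mu$ of $V$. For $S\in\widehat\WW$, the poles of $S^{\pm1}$ at $z_n$ have order less than $p$, and the pole at infinity has bounded order. So $\widehat\WW$ lies in a finite-dimensional space of rational matrices, from which it inherits its topology. Convergence in $\widehat\WW$ is the same as locally uniform convergence on $\C\setminus\{z_n\}$.

Let $v_\omega$ be a unit highest weight vector in the irreducible representation with highest weight $\omega$. Every weight $\mu$ of this representation satisfies $\langle\mu,P_n^-\rangle\ge\langle\omega,P_n^-\rangle$. Also $(v_\omega,Sv_\omega)\sim z^{\langle\omega,\gamma\rangle}$ at infinity, by \eqref{gauss}. Hence for $S\in\widehat\WW$
\begin{equation}\label{minor}
(v_\omega,Sv_\omega)=q_\omega(z)\prod_n(z-z_n)^{\langle\omega,P_n^-\rangle}~,
\end{equation}
where $q_\omega$ is a monic polynomial of degree $\langle\omega,\tilde\gamma\rangle$. The Gauss decomposition exists wherever these matrix elements are non-zero. Along a convergent sequence in $\widehat\WW$ their zeros stay bounded. So \eqref{gauss} holds on a common region $|z|\ge R$, where $u_\pm$ and $\ell$ converge uniformly.

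Finally, cover $\UU$ by the two sets
\[
\UU^\pm=\R^3\setminus\bigcup_n\{z=z_n,\ \pm(t-t_n)\le0\}~.
\]
We write $E_S$ for the bundle with holomorphic frames $e_\pm$ on $\UU^\pm$, glued by $e_-=e_+S$. A metric on $E_S$ is a pair $h_\pm$ with $h_-=S^\dagger h_+S$.

\section{Solutions near a defect and near infinity}\label{sec:local}

\subsection{Near a defect}

This subsection adapts Kronheimer's argument \cite{Kron} to the conditions \eqref{bcdefect}; compare \cite{CH,Smith,MY}. Place the defect at the origin, and drop the index $n$. Introduce $(\zeta_+,\zeta_-)\in\C^2$ by
\[
z=2\zeta_+\zeta_-~,\qquad r\pm t=2|\zeta_\pm|^2~.
\]
The chain rule gives $\sum_\pm\pd_{\bar\zeta_\pm}(h^{-1}\pd_{\zeta_\pm}h)=rK(h)$. So a solution of \eqref{K} lifts to an HYM metric on a punctured ball in $\C^2$.

The lift is invariant under the vector field $\xi$ generating $\zeta_\pm\mapsto e^{\pm i\vartheta}\zeta_\pm$. Its Chern connection $\hat A$ differs from the pullback of $A$ by a multiple of $X$. By \eqref{chern}, $\Psi:=\hat A(\xi)=-2rX$ in an invariant frame. Invariance and anti-self-duality then give
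\begin{equation}\label{lift}
\hat D\Psi=-\iota_\xi\hat F~,\qquad |\hat F|=\mathrm{const}\cdot|D(rX)|~.
\end{equation}

Suppose that $S$ has type $P$, and absorb the constant $2^P$ into $g_-$. Then
\begin{equation}\label{etilde}
\tilde e=e_+g_+^{-1}\zeta_+^{P}=e_-g_-^{-1}\zeta_-^{-P}
\end{equation}
is a holomorphic frame on the punctured ball in $\C^2$. We call a metric \emph{regular} at the defect if it is bounded in this frame. By Hartogs' theorem this does not depend on the choice of $g_\pm$.

\begin{lemma}\label{lem:defect}
A solution $h$ of \eqref{K} on $E_S$ satisfies \eqref{bcdefect} if and only if $S$ has type $P$ and $h$ is regular.
\end{lemma}

\begin{proof}
Assume \eqref{bcdefect}. The leading terms cancel in $D(rX)=X\,dr+r\star F$, which is therefore $O(r^{-1/2})$. By \eqref{lift}, $|\hat F|=O(|\zeta|^{-1})$, which is square integrable. By (T4) the connection extends smoothly over the origin.

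By \eqref{lift} the section $\Psi$ also extends smoothly, and $\Psi(0)$ is conjugate to $P$. The circle action is generated by the horizontal lift of $\xi$ plus $\Psi$. It therefore extends too, and acts by $\exp(\vartheta P)$ on a suitable frame over the origin.

Compose this action with right multiplication by $\exp(-\vartheta P)$. The result is a holomorphic circle action on the principal $G_\C$-bundle with a fixed point over the origin. By Cartan's linearization theorem it is linear in suitable coordinates. An invariant linear complement to the vertical directions is then a holomorphic frame $\tilde e$ for which $\tilde e\,\zeta_\pm^{\mp P}$ are circle-invariant. These two frames descend to $\UU^\pm$ near the defect, where they differ from $e_\pm$ by holomorphic functions of $z$. This gives \eqref{etilde} and \eqref{type}. The metric is smooth in the frame $\tilde e$, so it is regular.

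Conversely, let $h$ be regular. By (T2) there is a smooth HYM metric $h'$ on a small ball in $\C^2$ with the same boundary values. The function $\sigma(h,h')$ is bounded, subharmonic off the origin, and zero on the boundary. Hence it vanishes, and $h$ is smooth.

Now take a unitary frame at the origin in which $\Psi(0)=P$, and transport it along rays. By \eqref{lift}, $\Psi=P+O(|\zeta|^2)$ in this frame, and $D(rX)=O(1)$. Multiplying the frame by $(\zeta_\pm/|\zeta_\pm|)^{\mp P}$ gives unitary frames that descend. In these, \eqref{bcdefect} holds with errors $O(1)$ for $X$ and $O(r^{-1})$ for $F$.
\end{proof}

\subsection{Near infinity}\label{sec:far}

Maximal symmetry breaking forces a solution to become abelian at an exponential rate. For $SU(2)$ this is in \cite{JT}. We need a version with weak hypotheses.

\begin{lemma}\label{lem:good}
Let $(A,X)$ solve the Bogomolny equation outside a ball. Suppose that $|F|\to0$ and $X\to X_\infty$ in frames $\hat e_\pm$ related as in \eqref{dirac}. Outside a larger ball there is a gauge transformation $g$, with $\dist(g,T)\to0$, after which
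\begin{equation}\label{good}
|\nabla^k(A-A^\gamma)|+|\nabla^k(X-X^\gamma)|\le C_k\,r^{-2}\quad(k\ge0)~,\qquad |F-F^\gamma|\le C_0\,r^{-3}~.
\end{equation}
Here $\nabla$ is the Dirac covariant derivative. The radius and the constants depend only on $\gamma$, $X_\infty$ and the rates of convergence in the hypothesis.
\end{lemma}

\begin{proof}
By (T4) and elliptic regularity on unit balls, all covariant derivatives of $F$ and $X$ are bounded at large $r$. There $X$ is regular, and the frames in which it lies in the fundamental chamber form a $T$-bundle. This bundle is uniformly close to the Dirac bundle, so it is isomorphic to it.

Write $A=a+W$ according to $\mathfrak g=\mathfrak t\oplus\mathfrak t^\perp$. Then $|W|+|dX|\le C|DX|\to0$, and all covariant derivatives of $W$ are bounded. The Bogomolny equation splits as
\begin{equation}\label{split}
LW:=\star d_aW+[X,W]=-\star(W\wedge W)_{\mathfrak t^\perp}~,\qquad F_a=\star dX-(W\wedge W)_{\mathfrak t}~.
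\end{equation}

The operator $\star d_a$ is symmetric and $\ad X$ is skew. Their commutator is bounded by $C|dX|$. So for compactly supported $\mathfrak t^\perp$-valued one-forms $\eta$, in $L^2$ norms,
\[
\|L\eta\|^2\ge\|[X,\eta]\|^2-C\sup|dX|\,\|\eta\|^2~.
\]
As $X_\infty$ is regular, there is $c>0$ such that $\|L\eta\|\ge2c\|\eta\|$ whenever $\eta$ is supported far enough out. By \eqref{split} we may also assume $|LW|\le\frac c2|W|$ there.

Take $\eta=\chi\,e^{-c|\vec x-\vec x_0|}W$, where $\chi$ cuts off over a unit distance at $|\vec x-\vec x_0|=|\vec x_0|/2$. Then
\[
2c\|\eta\|\le\|L\eta\|\le\tfrac{3c}2\|\eta\|+C|\vec x_0|\,e^{-c|\vec x_0|/2}~.
\]
Thus the $L^2$ norm of $W$ on the unit ball about $\vec x_0$ is exponentially small. By interpolation, $W$ and all its derivatives decay exponentially.

Since $dF_a=0$, the second equation in \eqref{split} shows that $\Delta X$ decays exponentially, with all derivatives. The multipole expansion gives $X=X_\infty-\gamma'/2r+O(r^{-2})$, and this may be differentiated. The flux of $F_a$ identifies $\gamma'$ with the class of the $T$-bundle, so $\gamma'=\gamma$.

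The closed two-form $\varphi=F_a-F^\gamma$ therefore satisfies $\nabla^k\varphi=O(r^{-3-k})$. It has the primitive $a'=-\int_1^\infty s\,\iota_{\vec x}\varphi(s\vec x)\,ds$, with $\nabla^ka'=O(r^{-2-k})$. The exterior of a ball is simply connected, so $a$ is gauge equivalent to $A^\gamma+a'$. This proves \eqref{good}. The total gauge transformation approaches $T$ because $X\to X_\infty$ both before and after it.
\end{proof}

The next lemma controls the remaining phase at infinity. We write $\DD^\gamma$ for the operators $\DD_t,\DD_{\bar z}$ of the Dirac solution, acting by commutators.

\begin{lemma}\label{lem:limit}
Let $k$ be a $G_\C$-valued gauge transformation of the Dirac bundle outside a ball. If $\dist(k,T)\to0$ and $\DD^\gamma k=O(r^{-1-\delta})$ with $0<\delta<1$, then $k$ tends to a constant in $T$. The rate depends only on these bounds.
\end{lemma}

\begin{proof}
In a weight basis of $V$, the off-diagonal entries of $k$ tend to zero. A diagonal entry is a bounded function $\varphi$ with $\pd_t\varphi,\pd_{\bar z}\varphi=O(r^{-1-\delta})$. Cut it off so that it is smooth on $\R^3$. By Liouville's theorem, on each plane of constant $t$ it equals a constant $c(t)$ plus the Cauchy transform of $\pd_{\bar z}\varphi$. That transform is bounded by
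\[
C\int\frac{d^2w}{|z-w|\,(1+|t|+|w|)^{1+\delta}}\le C'(1+r)^{-\delta}~.
\]
Finally, $c(t)=\lim_{z\to\infty}\varphi(z,t)$ is independent of $t$, since $\pd_t\varphi\to0$.
\end{proof}

We call frames \emph{good} if \eqref{good} holds in them. For a singular monopole, the transformation $g$ of Lemma \ref{lem:good} relates two gauges that both obey \eqref{bcinfty}. So Lemma \ref{lem:limit} applies, and after a constant rotation $g\to1$. Every point of $\MM(P)$ thus has a representative with good frames.

We can now define the topology of $\widehat\MM$. A sequence converges if it can be described by unitary frames on a fixed open cover of $\UU$ so that the fields and transition functions converge smoothly on compact sets. The frames must include good frames outside a fixed ball, with constants $C_k$ that are uniform along the sequence. A set is closed if it contains the limits of its convergent sequences.

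\section{From monopoles to scattering matrices}\label{sec:forward}

Fix a singular monopole and good frames $\hat e_\pm$. We first construct holomorphic frames $e_\pm$ on $\UU^\pm$ with
\begin{equation}\label{jost}
e_\pm=\hat e_\pm\,(1+o(1))\,e^{f_\pm}\qquad\text{as }t\to\pm\infty~,\text{ locally uniformly in }z~.
\end{equation}
On a single vertical line, two solutions of $\DD_te=0$ with this behavior differ by a constant $g$ such that $e^{f_\pm}ge^{-f_\pm}\to1$. Such a $g$ has a Gauss decomposition, and it follows that $g\in U_\mp$.

In the frame $\hat e_+$ we have $\DD_t=\pd_t-iX^\gamma+Q$, where $Q=O(r^{-2})$. For $e=\hat e_+e^\kappa e^{f_+}$ with $\kappa\in\mathfrak g_\C$, the equation $\DD_te=0$ reads
\begin{equation}\label{ode}
\pd_t\kappa-[iX^\gamma,\kappa]=-\frac{\ad\kappa}{e^{\ad\kappa}-1}\,Q~.
\end{equation}
Consider this on $t\ge t_0$. Integrate the $\mathfrak n_+$ and $\mathfrak t_\C$ components from $+\infty$, and the $\mathfrak n_-$ components from $t_0$. The integral kernels are bounded by $1$, and they decay exponentially for the root components. Also $\int_{t_0}^\infty|Q|\,dt\le C/t_0$ for all $z$.

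For large $t_0$ we therefore have a contraction on a small ball in the Banach space of continuous functions of $t$ that vanish at $+\infty$. By \eqref{good}, the $z$-derivatives of $Q$ and $X^\gamma$ are integrable in $t$. So the fixed point is a smooth function of $z$ with values in this Banach space. In particular $\kappa\to0$ and $\pd_{\bar z}\kappa\to0$ as $t\to+\infty$, locally uniformly in $z$.

Since $[\DD_t,\DD_{\bar z}]=0$, the quantity $\beta=e^{-1}\DD_{\bar z}e$ is independent of $t$. We have
\[
\Ad(e^{f_+})\beta=e^{-\kappa}\Big(\pd_{\bar z}e^\kappa-[\pd_{\bar z}f_+,e^\kappa]+O(r^{-2})\Big)\longrightarrow0~,
\]
which forces $\beta\in\mathfrak n_-$. The equation $\pd_{\bar z}u+\beta u=0$ then has a smooth solution $u:\C\to U_-$, found by solving scalar $\bar\pd$-equations along the central series. The frame $e_+=eu$ is holomorphic and satisfies \eqref{jost}. It extends to $\UU^+$ by solving $\DD_te_+=0$. The frame $e_-$ is constructed in the same way.

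Define $S$ by $e_-=e_+S$. It is holomorphic on $\C\setminus\{z_n\}$, and by Lemma \ref{lem:defect} it has type $P_n$ at $z_n$.

To find its charge, take $|z|$ large and solve \eqref{ode} on the whole line, now integrating the $\mathfrak n_-$ components from $-\infty$. Since $\int|Q|\,dt\le C/|z|$, there is a solution with $|\kappa|\le C/|z|$. It tends to $0$ as $t\to+\infty$, and to an element $-\ell(z)\in\mathfrak t_\C$ as $t\to-\infty$. For the corresponding frame $e$, the behavior at the two ends shows that
\begin{equation}\label{far}
e=\hat e_+e^\kappa e^{f_+}=e_+u_-~,\qquad e\,z^\gamma e^\ell=e_-u_+^{-1}~,\qquad |\kappa|+|\ell|\le C/|z|~,
\end{equation}
for some $u_\pm(z)\in U_\pm$. This is \eqref{gauss}, and the factors are holomorphic because $S$ is.

The freedom in \eqref{jost} is exactly multiplication of $e_\pm$ by entire maps into $U_\mp$. We use it to normalize $S$. Condition \eqref{jost} is unchanged by gauge transformations that tend to $1$, so we have defined a map $\MM(P)\to\WW(P)$.

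The resulting map $\widehat\MM\to\widehat\WW$ is continuous. Along a convergent sequence, $Q$ and its $z$-derivatives converge in $L^1(dt)$, locally uniformly in $z$, by dominated convergence. Hence $\kappa$ and $\beta$ converge. The solutions $u$ can be chosen to converge, since $\pd_{\bar z}$ is an open surjection of $C^\infty(\C)$ onto itself. Thus $e_\pm$ and $S$ converge locally uniformly. The region on which \eqref{far} holds is uniform, so the normalized matrices converge as well.

\section{From scattering matrices to monopoles}\label{sec:inverse}

\subsection{A reference metric}

Let $S\in\WW(P)$, and let \eqref{gauss} hold on $|z|\ge R$, with $R>\max|z_n|$. Choose a smooth cutoff $\chi(z)$ that vanishes near $|z|\le R$ and equals $1$ for $|z|\ge2R$. Put $\tilde u_\pm=\exp(\chi\log u_\pm)$. Choose also a smooth function $\psi$ of $t/r$ that equals $0$ for $t/r\ge\frac12$ and $1$ for $t/r\le-\frac12$.

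On the cones $\pm t>-\frac34r$, outside a large ball, define frames of $E_S$ by
\begin{equation}\label{eS}
\hat e^S_+=e_+\,\tilde u_-\,e^{\psi\ell}\,e^{-f_+}~,\qquad \hat e^S_-=e_-\,\tilde u_+^{-1}\,e^{(\psi-1)\ell}\,e^{-f_-}~.
\end{equation}
On the overlap we have $|z|\ge2R$, and \eqref{gauss} gives $\hat e^S_-=\hat e^S_+(z/|z|)^\gamma$. We declare these frames unitary.

In the frames \eqref{eS}, the operators $\DD_t,\DD_{\bar z}$ differ from those of the Dirac solution by two kinds of terms.
\begin{itemize}
\item The first kind are $\ell\,\pd_t\psi$ and $\ell\,\pd_{\bar z}\psi$. They lie in $\mathfrak t_\C$, and their $k$-th derivatives are $O(r^{-2-k})$.
\item The second kind are $\Ad(e^{f_+})(\tilde u_-^{-1}\pd_{\bar z}\tilde u_-)$ and its analog on the lower cone. They are supported in $R\le|z|\le2R$. They lie in $\mathfrak n_\mp$ for $t\to\pm\infty$, so they decay exponentially with all derivatives.
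\end{itemize}
Hence $F_{xy}-D_tX=O(r^{-3})$ for this metric.

Extend the metric over $\UU$ by interpolating along geodesics of $G_\C/G$, with fixed cutoffs, to the metrics $h_+=1$ and $h_-=1$. Call the result $h^S$. If $S_j\to S$ in $\widehat\WW$, we can use one $R$ for all $j$. Then $h^{S_j}_\pm\to h^S_\pm$ smoothly on compact subsets of $\UU^\pm$, and the estimates above are uniform in $j$.

\subsection{Existence}\label{sec:exist}

Modify $h^S$ near each defect so that the frame \eqref{etilde} is unitary there. The modified metric $h_0$ solves \eqref{K} near the defects, so $|K(h_0)|\le C(1+r)^{-3}$ on all of $\UU$.

We solve \eqref{K} by exhaustion, as in \cite{NR}. Let $\Omega$ be a large ball with small balls around the defects removed. Apply (T2) on $\Omega\times S^1$ with boundary values $h_0$. By uniqueness the solution $h_\Omega$ is circle-invariant. The function
\begin{equation}\label{barrier}
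b=(1+r^2)^{-1/4}\qquad\text{satisfies}\qquad \Delta b\le-\tfrac14(1+r^2)^{-5/4}~.
\end{equation}
By (T1) and the maximum principle, $\sigma(h_\Omega,h_0)\le Cb$, with $C$ independent of $\Omega$. By (T3), as $\Omega$ exhausts $\UU$ a subsequence converges to a solution $h$ with
\[
\sigma(h,h_0)\le Cb~.
\]
This solution is regular at the defects, so it satisfies \eqref{bcdefect} by Lemma \ref{lem:defect}.

At infinity, write $h=e^{2s}$ in the frames $\hat e^S_\pm$, with $s$ Hermitian. Then $s\to0$. By (T3) on unit balls and interpolation, all derivatives of $s$ tend to zero as well. In the unitary frames $\hat e^S_\pm e^{-s}$ we therefore have $X\to X_\infty$ and $F\to0$.

Lemma \ref{lem:good} now supplies good frames $\hat e_\pm=\hat e^S_\pm k$, where $k=e^{-s}g$ and $\dist(k,T)\to0$. The operators $\DD$ differ from those of the Dirac solution by $O(r^{-2})$ in both $\hat e^S_\pm$ and $\hat e_\pm$. Hence $\DD^\gamma k=O(r^{-2})$. By Lemma \ref{lem:limit}, after a constant rotation we have
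\begin{equation}\label{match}
\hat e_\pm=\hat e^S_\pm\,(1+o(1))\qquad\text{uniformly as }r\to\infty~.
\end{equation}

We have constructed a point $\mathsf m(S)\in\MM(P)$. Since $e^{f_\pm}\tilde u_\mp e^{-f_\pm}\to1$ as $t\to\pm\infty$, equations \eqref{eS} and \eqref{match} show that $e_\pm$ satisfy \eqref{jost}. So the scattering matrix of $\mathsf m(S)$ is $S$.

\subsection{Uniqueness}

Take any singular monopole with scattering matrix $S$. Its frames $e_\pm$ identify its complexified bundle with $E_S$. We claim that its good frames satisfy \eqref{match}.

For large $|z|$, equations \eqref{far} and \eqref{eS} give $\hat e^S_+=\hat e_+e^\kappa e^{\psi\ell}=\hat e_+(1+O(1/|z|))$, uniformly in $t$. The same estimate follows for $\hat e_-^S$. For bounded $z$ and $t\to\pm\infty$, the claim follows from \eqref{jost}. These two cases cover every sequence tending to infinity.

The metric $h'$ of this monopole therefore satisfies $\sigma(h',h)\to0$ at infinity, where $h$ is the metric of $\mathsf m(S)$. Both metrics are regular at the defects, so $\sigma(h',h)$ is bounded. By \eqref{unique}, $h'=h$. By \eqref{match}, the two sets of good frames agree at infinity. The monopole is thus equal to $\mathsf m(S)$ in $\MM(P)$, and $\MM(P)\to\WW(P)$ is a bijection.

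\section{Monopole bubbling}\label{sec:bubbling}

It remains to show that $S\mapsto\mathsf m(S)$ is continuous on $\widehat\WW$. Let $S_j\to S$, and let $h_j$ and $h$ be the corresponding solutions. The type of $S$ may be lower than that of the $S_j$. The frames \eqref{etilde} then degenerate, and the bound of section \ref{sec:exist} is no longer uniform. We replace it by two estimates, one outside the defects and one near them, which close on each other. All constants below are independent of $j$.

Put $\sigma_j=\sigma(h_j,h^{S_j})$, using the unmodified reference metrics. Let $M_j(\epsilon)$ be the maximum of $\sigma_j$ over the spheres $r_n=\epsilon$. Fix $\rho$ so that the closed discs $|z-z_n|\le\rho$ are disjoint, and let $\epsilon=\rho/2N_t$. (If $N_t=0$, the bound of section \ref{sec:exist} is already uniform.)

Outside the balls of radius $\epsilon$ we have $\Delta\sigma_j\ge-C(1+r)^{-3}$, and $\sigma_j\to0$ at infinity. The maximum principle gives
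\begin{equation}\label{outer}
\sigma_j\le Cb+M_j(\epsilon)\sum_n\frac{\epsilon}{r_n}~,\qquad\text{and hence}\qquad M_j(\rho)\le C+\tfrac12M_j(\epsilon)~.
\end{equation}

Now work in the ball of radius $\rho$ about a defect, placed at the origin. Consider
\[
\varphi_\pm=\log\tr h_{j,\pm}+p\log(r\pm t)~,
\]
with $p$ as in section \ref{sec:W}. The constant matrix $1$ solves \eqref{K}, and $\log(r\pm t)$ is harmonic. So by (T1), $\varphi_\pm$ is subharmonic away from the half-line $r\pm t=0$.

Moreover $\varphi_\pm\to-\infty$ on that half-line. At the origin this follows from regularity and \eqref{etilde}. Elsewhere it follows from $h_-=S_j^\dagger h_+S_j$ and $(r+t)(r-t)=|z|^2$, because the poles of $S_j^{\pm1}$ have order less than $p$. Thus $\varphi_\pm$ is bounded by its maximum on the sphere $r=\rho$.

On the hemisphere $\pm t\ge0$ of that sphere we have $\tr h_{j,\pm}\le Ce^{M_j(\rho)}$. On the opposite hemisphere we use the gluing rule. The matrices $z^pS_j^{\pm1}$ are uniformly bounded on $|z|\le\rho$, by the maximum modulus principle, so there
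\[
\tr h_{j,\pm}\le C|z|^{-2p}\,\tr h_{j,\mp}~,\qquad (r\pm t)^p\le C|z|^{2p}~.
\]
Hence $\varphi_\pm\le M_j(\rho)+C$ throughout the ball. In particular
\begin{equation}\label{inner}
\tr h_{j,\pm}\le Ce^{M_j(\rho)}\,r^{-p}\qquad\text{for }\pm t\ge0,\ r\le\rho~.
\end{equation}
Taking $r=\epsilon$ gives $M_j(\epsilon)\le M_j(\rho)+C$. Together with \eqref{outer}, this bounds $M_j(\rho)$ and $M_j(\epsilon)$ uniformly in $j$.

By \eqref{outer}, \eqref{inner} and (T3), a subsequence of $h_{j,\pm}$ converges smoothly on compact subsets of $\UU^\pm$ to a solution $h_\infty$ on $E_S$. By \eqref{outer}, $\sigma(h_\infty,h^S)\to0$ at infinity. Both $h_\infty$ and $h$ obey a bound of the form \eqref{inner}, so
\[
\sigma(h_\infty,h)\le C+2p\log(1/r_n)
\]
near each defect. This is $o(1/r_n)$, and \eqref{unique} gives $h_\infty=h$.

Finally, \eqref{outer} makes the decay of $s$ in section \ref{sec:exist} uniform in $j$. Lemmas \ref{lem:good} and \ref{lem:limit} then give good frames with uniform constants, for which \eqref{match} holds uniformly. The transformations $g_j$ to these frames relate connections that are locally bounded in $C^\infty$, so a further subsequence of them converges. The limiting frames are good and satisfy \eqref{match}. Thus every subsequence of $\mathsf m(S_j)$ has a subsequence that converges to $\mathsf m(S)$. This proves part (a) of the theorem.\footnote{If $S_j$ and $S$ have the same type at $z_n$, the convergence extends over that defect. The orbit map onto the set of cosets of given type has local sections, so $g_\pm$ in \eqref{type} can be chosen to converge. The lifted metrics then converge on a small three-sphere, and smoothly inside it by (T1) and (T3). So (c) also holds for this stronger notion of convergence.}

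\section{Non-emptiness and connectedness}\label{sec:algebra}

By (a), the remaining statements concern $\widehat\WW$ alone. In the language of slices they are essentially contained in \cite{BFN,Zhou}. We give short proofs in our conventions.

\subsection{When the moduli space is non-empty}

Let $S\in\WW(P)$. Consider the class in $\pi_1(G_\C)$ of the restriction of $S$ to a large circle. It equals $[\gamma]$ by \eqref{gauss}, and $\sum_n[P_n]$ by \eqref{type}. So $\tilde\gamma$ lies in the co-root lattice. By \eqref{minor}, $\langle\omega,\tilde\gamma\rangle=\deg q_\omega\ge0$ for every dominant $\omega$. Taking for $\omega$ a multiple of the $I$-th fundamental weight gives $\tilde m^I\ge0$.

For the converse, we note that the product of normalized matrices of charges $\gamma$ and $\gamma'$ has charge $\gamma+\gamma'$. Indeed, the middle factor $u_+u_-'$ tends to $1$ at infinity. It therefore has a Gauss decomposition whose Cartan part tends to $1$, and conjugation by the torus preserves $U_\pm$.

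Let $S_I$ be the image of
\[
\begin{pmatrix}z&-1\\1&0\end{pmatrix}=\begin{pmatrix}1&0\\1/z&1\end{pmatrix}\begin{pmatrix}z&0\\0&1/z\end{pmatrix}\begin{pmatrix}1&-1/z\\0&1\end{pmatrix}
\]
under the homomorphism $SL_2\to G_\C$ of the $I$-th simple root. It is entire and normalized, with charge $H_I$. Start from $\prod_n(z-z_n)^{P_n^-}$. For each $I$ multiply $\tilde m^I$ times by $S_I$, normalizing after each step. The types do not change, and the final charge is $\gamma$. This proves (b).

\subsection{Connectedness and density}

The cosets of $S$ at $z_n$, modulo right multiplication by holomorphic germs, are points of the affine Grassmannian. It is standard that the cosets of type $\preceq P_n$ form an irreducible projective variety $\overline{\mathrm{Gr}}_n$, in which those of type exactly $P_n$ form a non-empty Zariski open subset. Choose an integer $k_0\ge\max_\alpha|\langle\alpha,\gamma\rangle|$, and let $Y$ be the affine space of functions
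\[
y(z)=\exp\sum_{k=1}^{k_0}y_kz^{-k}~,\qquad y_k\in\mathfrak n_-~.
\]

A point $(y,L)\in Y\times\prod_n\overline{\mathrm{Gr}}_n$ defines a $G_\C$-bundle on $\mathbb P^1$, framed at infinity. Its local frames are the meromorphic $G_\C$-valued functions $S'$ that are regular on $\C\setminus\{z_n\}$, lie in the coset $L_n$ at $z_n$, and make $z^{-\gamma}y^{-1}S'$ regular at infinity.

Triviality of a bundle on $\mathbb P^1$ is an open condition in algebraic families. So the points $(y,L)$ that give a trivial bundle form a Zariski open set $Z$. Over $Z$ there is a unique global frame $S'$ with $z^{-\gamma}y^{-1}S'\to1$ at infinity, and it depends algebraically on $(y,L)$. The Gauss decomposition of $z^{-\gamma}y^{-1}S'$ shows that $S'$ has charge $\gamma$. Normalizing $S'$ defines a continuous map $Z\to\widehat\WW$ that preserves types.

This map is onto. Given $S\in\widehat\WW$, let $L_n$ be its cosets, and obtain $y$ by truncating the series $\log u_-$ at order $k_0$. Then $\log(y^{-1}u_-)=O(z^{-k_0-1})$. Hence $z^{-\gamma}y^{-1}S\to1$, and $S'=S$.

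The preimage of $\WW(P)$ is therefore a Zariski open subset of the irreducible variety $Y\times\prod_n\overline{\mathrm{Gr}}_n$. If it is non-empty, it is path connected and dense in the classical topology. So $\WW(P)$ is path connected and dense in $\widehat\WW$. This proves (c).

\section{Comparison with the brane picture}\label{sec:examples}

\subsection{One $PSU(2)$ monopole and a defect}

Place one defect at the origin, with $P^-=-\frac k2H$ and $k\ge1$, and take $\tilde\gamma=H$. Up to a scalar, the elements of $\widehat\WW$ are
\[
S=\begin{pmatrix}z-w&b\\c&d(z)\end{pmatrix}~,\qquad\det S=z^k~,
\]
where $w,b,c$ are constants and $d$ is a polynomial. The determinant condition fixes $d$ and requires $bc=-w^k$. Hence $\widehat\MM$ is homeomorphic to $\C^2/\mathbb Z_k$.

The type drops only where $S(0)=0$. This happens at $w=b=c=0$ when $k\ge2$, and never when $k=1$. We recover the results of \cite{CK} that were used in \cite{MRV2}: a D1-string can become stuck on a defect with $k\ge2$, but not on a minimal one.

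\subsection{The general bubbling locus}

By (b) and (c), the screened charges $P'\preceq P$ that occur are exactly those with $\gamma-\sum_nP_n'^-\ge0$. Every solution with such charges is a limit of solutions with charges $P$. Thus the absorption of monopoles by a defect can always be reversed, as suggested in \cite{MRV2}.

For one defect at the origin, $S\mapsto S^{-1}$ identifies $\widehat\WW$ with the generalized slice $\overline\WW{}^\lambda_\mu$ of \cite[section 2(xi)]{BFN}, where
\[
\lambda=-P^-~,\qquad\mu=-\gamma~.
\]
Its open stratum is smooth \cite{MW}, of complex dimension $2\sum_I\tilde m^I$ \cite{BFN}. So $\MM(P)$ is a manifold of exactly the dimension computed in \cite{MRV1}. The transverse slice to the stratum of charge $P'$ is $\overline\WW{}^\lambda_\nu$, with $\nu=-P'^-$ \cite{Zhou}. By (a), this describes the local topology of $\widehat\MM$ along every bubbling locus.

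These loci need not be orbifold singularities, which is the form anticipated in \cite{MRV2}. Take $G=SU(3)$, $P^-=-H_1-H_2$ and $\gamma=0$. Then $S(\infty)=1$, and $S^{\pm1}$ have at most simple poles in the defining representation. Thus
\[
\widehat\WW=\{1+N/z\ :\ N^2=0\}~,
\]
which is the closure of the minimal nilpotent orbit. The link of the fully screened point $N=0$ is a seven-manifold $SU(3)/U(1)$. Its second Betti number is $1$, which is impossible for the link of an orbifold point.

\subsection{Monopole extraction and wall-crossing}

The Cartan-valued solution with one defect and $\gamma=P$ has $S=z^P$. In \cite{MRV2}, monopole extraction is a motion from this solution to one with mobile monopoles and a pure defect, and the existence of such a path rests on an assumption of connectedness. Part (c) supplies that assumption.

The variety $\widehat\WW$ depends on $X_\infty$ only through its Weyl chamber. So the homeomorphism type of the moduli space is constant within a chamber. The criteria of \cite{MRV2} for the moduli space to become empty across a wall, when anti-D1-strings are left over, now follow from (b).

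\section{Conclusions}

We have shown that singular monopoles on $\R^3$ with maximal symmetry breaking are classified by their scattering matrices, and that the classification is continuous under bubbling. The conjectures of \cite{MRV1,MRV2} on non-emptiness and connectedness follow for every compact semisimple group, including the exceptional ones.

Two questions are not addressed here. We have not compared the complex and symplectic structures of $\WW(P)$ with those induced by the $L^2$ metric on $\MM(P)$. We have also assumed throughout that $X_\infty$ is regular. Without that assumption the exponential decay in Lemma \ref{lem:good} fails, and the analysis at infinity would have to be replaced.

\begin{thebibliography}{99}

\bibitem{MRV1} G.~W.~Moore, A.~B.~Royston and D.~Van den Bleeken, \emph{Parameter counting for singular monopoles on $\R^3$}, arXiv:1404.5616.

\bibitem{MRV2} G.~W.~Moore, A.~B.~Royston and D.~Van den Bleeken, \emph{Brane bending and monopole moduli}, arXiv:1404.7158.

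\bibitem{Don84} S.~K.~Donaldson, \emph{Nahm's equations and the classification of monopoles}, Commun.\ Math.\ Phys.\ 96 (1984) 387.

\bibitem{Hur} J.~Hurtubise, \emph{Monopoles and rational maps: a note on a theorem of Donaldson}, Commun.\ Math.\ Phys.\ 100 (1985) 191; \emph{The classification of monopoles for the classical groups}, ibid.\ 120 (1989) 613.

\bibitem{Jarvis} S.~Jarvis, \emph{Euclidean monopoles and rational maps}, Proc.\ London Math.\ Soc.\ 77 (1998) 170; \emph{Construction of Euclidean monopoles}, ibid.\ 193.

\bibitem{Kron} P.~B.~Kronheimer, \emph{Monopoles and Taub-NUT metrics}, M.Sc.\ thesis, Oxford (1985).

\bibitem{KW} A.~Kapustin and E.~Witten, \emph{Electric-magnetic duality and the geometric Langlands program}, hep-th/0604151.

\bibitem{Norbury} P.~Norbury, \emph{Magnetic monopoles on manifolds with boundary}, arXiv:0804.3649.

\bibitem{CH} B.~Charbonneau and J.~Hurtubise, \emph{Singular Hermitian-Einstein monopoles on the product of a circle and a Riemann surface}, arXiv:0812.0221.

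\bibitem{Smith} B.~H.~Smith, \emph{Singular $G$-monopoles on $S^1\times\Sigma$}, arXiv:1501.03337.

\bibitem{Moch} T.~Mochizuki, \emph{Triply periodic monopoles and difference modules on elliptic curves}, arXiv:1903.03264.

\bibitem{CK} S.~A.~Cherkis and A.~Kapustin, \emph{Singular monopoles and supersymmetric gauge theories in three dimensions}, hep-th/9711145; \emph{Singular monopoles and gravitational instantons}, Commun.\ Math.\ Phys.\ 203 (1999) 713.

\bibitem{BC} C.~D.~A.~Blair and S.~A.~Cherkis, \emph{Singular monopoles from Cheshire bows}, arXiv:1010.0740.

\bibitem{Maslov} \emph{Maslov dequantization of the Bogomolny equations}, arXiv:2612.36619.

\bibitem{BDG} M.~Bullimore, T.~Dimofte and D.~Gaiotto, \emph{The Coulomb branch of 3d $\mathcal N=4$ theories}, arXiv:1503.04817.

\bibitem{BFN} A.~Braverman, M.~Finkelberg and H.~Nakajima, \emph{Coulomb branches of 3d $\mathcal N=4$ quiver gauge theories and slices in the affine Grassmannian}, arXiv:1604.03625.

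\bibitem{NT} H.~Nakajima and Y.~Takayama, \emph{Cherkis bow varieties and Coulomb branches of quiver gauge theories of affine type A}, Selecta Math.\ 23 (2017) 2553.

\bibitem{MW} D.~Muthiah and A.~Weekes, \emph{Symplectic leaves for generalized affine Grassmannian slices}, arXiv:1902.09771.

\bibitem{Zhou} Y.~Zhou, \emph{Note on some properties of generalized affine Grassmannian slices}, arXiv:2011.04109.

\bibitem{Tamagni} S.~Tamagni, \emph{A scattering transform for noncommutative instantons}, arXiv:2601.07949.

\bibitem{Simpson} C.~T.~Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J.\ Amer.\ Math.\ Soc.\ 1 (1988) 867.

\bibitem{Don92} S.~K.~Donaldson, \emph{Boundary value problems for Yang--Mills fields}, J.\ Geom.\ Phys.\ 8 (1992) 89.

\bibitem{BS} S.~Bando and Y.-T.~Siu, \emph{Stable sheaves and Einstein-Hermitian metrics}, in Geometry and Analysis on Complex Manifolds, World Scientific (1994) 39.

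\bibitem{JW} A.~Jacob and T.~Walpuski, \emph{Hermitian Yang--Mills metrics on reflexive sheaves over asymptotically cylindrical K\"ahler manifolds}, arXiv:1603.07702.

\bibitem{Uhl} K.~Uhlenbeck, \emph{Removable singularities in Yang--Mills fields}, Commun.\ Math.\ Phys.\ 83 (1982) 11; \emph{Connections with $L^p$ bounds on curvature}, ibid.\ 31.

\bibitem{MY} T.~Mochizuki and M.~Yoshino, \emph{Some characterizations of Dirac type singularity of monopoles}, Commun.\ Math.\ Phys.\ 356 (2017) 613.

\bibitem{JT} A.~Jaffe and C.~Taubes, \emph{Vortices and Monopoles}, Birkh\"auser (1980).

\bibitem{NR} L.~Ni and H.~Ren, \emph{Hermitian-Einstein metrics for vector bundles on complete K\"ahler manifolds}, Trans.\ Amer.\ Math.\ Soc.\ 353 (2001) 441.

\end{thebibliography}
\end{document}
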